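\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\C{\mathcal{C}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\J{\mathcal{J}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\GG{\mathbb{G}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cc{\mathsf{c}}
\def\bc{\mathbf{c}}
\def\1{\mathbf{1}}
\let\eps=\varepsilon
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\bdist}{\overline{\dist}}

\begin{document}

\title[Poisson law for typical diffeomorphisms]{Poisson law for the SRB measures of almost every diffeomorphism}
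\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth diffeomorphisms of a closed manifold of any dimension. We prove that for almost every such map, in the sense of prevalence, all the ergodic SRB measures obey the Poisson law: the rescaled times of visit to a ball with typical center converge to a Poisson process as the radius goes to zero. Zero Lyapunov exponents are allowed. We assume no tower, no dominated splitting, no mixing and no condition on coronas. The same result holds among volume preserving maps, symplectic maps and compact group extensions. It is false with ``every map'' in place of ``almost every map''.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A chaotic orbit is expected to enter a small ball at times which look like those of a Poisson process. This principle underlies the theory of extreme values for deterministic systems, and it has been verified for many particular classes of maps. It is natural to ask whether it holds for a typical chaotic system, about which nothing is known beyond the presence of a positive Lyapunov exponent.

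Let $f$ be a diffeomorphism of a closed Riemannian manifold $\M$ with an ergodic invariant probability measure $\mu$. The visits of the orbit of $y$ to the ball $B(x,r)$ are recorded by the point process
\[
\mathcal N_{x,r}(y)=\sum_{n\ge0}\1_{B(x,r)}(f^ny)\,\delta_{n\mu(B(x,r))}.
\]
We say that $\mu$ satisfies the \emph{Poisson law at $x$} if, as $r\to0$, this process converges in distribution under $\mu$ to the Poisson process of intensity one on $[0,\infty)$. We call $\mu$ an \emph{SRB measure} if it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. Some of its exponents may vanish. Our main result, Theorem~\ref{THM}, is the following.

\medskip
\emph{For almost every $C^\infty$ diffeomorphism, every ergodic SRB measure satisfies the Poisson law at almost every point.}
\medskip

Here ``almost every'' is understood in the sense of prevalence \cite{hsy}. We construct one random diffeomorphism, as close to the identity as desired, whose composition with any given map almost surely has the stated property. The perturbation is drawn once, and the resulting dynamics is deterministic.

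Poisson laws in uniformly hyperbolic dynamics go back to Pitskel \cite{pit} and Hirata \cite{hir}. For balls and SRB measures, Chazottes and Collet \cite{cc} treated Young towers with exponential tails. P\`ene and Saussol \cite{ps}, whose paper is our starting point, reached polynomial tails under a condition on the measure of coronas. See also Haydn and Wasilewska \cite{hw}, and Bunimovich and Su \cite{bs} for rates of convergence. In the presence of zero exponents, the results known to us rest on strong quantitative hypotheses. Dolgopyat \cite{dol} treats some partially hyperbolic maps whose unstable leaves equidistribute rapidly. Dolgopyat, Fayad and Liu \cite{dfl} assume that a smooth measure is exponentially mixing of all orders, a property which Maldonado and O'Hare \cite{mo} recently derived from exponential mixing and a tail bound on Pesin sets. Auer \cite{auer} treats certain products and skew products. None of these hypotheses is known for typical maps. On the other hand, Galatolo, Rousseau and Saussol \cite{grs} found toral extensions which mix polynomially and have degenerate return time statistics. So zero exponents can destroy the Poisson law. Our theorem shows that this is exceptional, even among smooth compact group extensions, where zero exponents cannot be perturbed away.

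The difficulty caused by a zero exponent is that nearby unstable disks are no longer joined by stable manifolds, so their images cannot be compared by the usual coupling. We compare them with the help of the parameter. In time $N$ a disk splits into exponentially many pieces. Since most pairs of pieces follow different routes, the remote digits of the parameter displace them in unrelated ways. The image of the disk is thereby smoothed in the neutral directions, and forgets a small translation of the initial disk. This is a version of the transversality method (see \cite{pesc}). Randomly chosen local perturbations were used by Tsujii \cite{tsu} to study physical measures of partially hyperbolic surface maps. The use of exponentially thin boxes along unstable manifolds when there are zero exponents is inspired by Dolgopyat, Kanigowski and Rodriguez Hertz \cite{dkr}. Our estimate is uniform over all disks, and this is why one null set of parameters serves for all SRB measures.

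The second step turns this loss of memory into a statement which involves no rate. We observe the orbit at geometrically spaced times with exponentially increasing precision, and we show that the law of these observations given the past is absolutely continuous with respect to their unconditional law. Together with the ergodic theorem, this replaces the decay of correlations. Short returns are handled by the density point argument of \cite{ps}.

\section{Assumptions}\label{sec:ass}

Throughout, smooth means $C^\infty$, and $\M$ is a closed smooth Riemannian manifold of dimension $d\ge2$, embedded isometrically in some $\RR^{d'}$. A compact Lie group $K$ acts freely on $\M$ by isometries, and we set $\bdist(y,y')=\min_{\gamma\in K}\dist(y,\gamma y')$. The main case is that of the trivial group, where $\bdist=\dist$. We fix an arbitrary smooth diffeomorphism $f_0$ of $\M$ which commutes with $K$. The constants implied by $\precsim$, $\approx$ and $O(\cdot)$ do not depend on the scale under consideration.

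\subsection{The perturbation}
For each $k\ge1$ we take a finite family $(X_{k,i})_{i\in I_k}$ of smooth $K$-invariant vector fields with the following properties, where $C$ and $C_m$ do not depend on $k$.
\begin{itemize}
\item[(P1)] \underline{Localization}: the support of $X_{k,i}$ has $\bdist$-diameter at most $C2^{-k}$, and each point lies in at most $C$ supports of level $k$.
\item[(P2)] \underline{Regularity}: $\|X_{k,i}\|_{C^m}\le C_m2^{km}$ for all $m\ge0$.
\item[(P3)] \underline{Spanning}: $\max_i|\langle\zeta,X_{k,i}(y)\rangle|\ge|\zeta|/C$ for all $y\in\M$ and $\zeta\in T_y\M$.
\end{itemize}
Such families are obtained by multiplying local invariant frames by bump functions of width $2^{-k}$ on $\M/K$. Conservative choices are given in Section~\ref{sec:cons}.

Let $\PP$ be the law of a family $\omega=(\omega_{k,i})$ of independent variables, uniform on $[-1,1]$. Fix $\sigma_0>0$ and put $\sigma_k=\sigma_02^{-k^2}$. Let $\Theta_k^s$ be the flow of $\sigma_k\sum_i\omega_{k,i}X_{k,i}$, and set
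\[
\Theta_\omega=\lim_{k\to\infty}\Theta^1_k\circ\dots\circ\Theta^1_1,\qquad f_\omega=\Theta_\omega\circ f_0 .
\]
Since $\sum_k\sigma_k2^{km}<\infty$ for every $m$, the $\Theta_\omega$ are smooth diffeomorphisms commuting with $K$. They and their inverses form a bounded set in $C^\infty$, and they tend to the identity uniformly in $\omega$ as $\sigma_0\to0$.

If we add a vector $\theta$ to the coordinates of level $k$ of $\omega$, then Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
\|f_{\omega+\theta}-f_\omega\|_{C^1}\precsim|\theta|_\infty,\\
f_{\omega+\theta}=f_\omega+\sigma_k\sum_{i\in I_k}\theta_i\,\tilde X_i\circ f_\omega+O(|\theta|_\infty^2).
\end{gathered}
\end{equation}
Here $\tilde X_i=\int_0^1(\Theta_{>k}\circ\Theta_k^s)_*X_{k,i}\,ds$, where $\Theta_{>k}$ is the composition of the factors of level greater than $k$. The maps $\Theta_{>k}\circ\Theta^s_k$ are $O(2^k\sigma_k)$-close to the identity in $C^1$. Hence, for large $k$, the fields $\tilde X_i$ satisfy (P3) and the diameter bound of (P1) with a larger constant.

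\subsection{SRB measures}
Let $\mu$ be an ergodic SRB measure of a smooth diffeomorphism $f$. We write $E^u$ for the sum of the Oseledets spaces with positive exponents, $u$ for its dimension, $W^u(y)$ for the global unstable manifold and $\dist^u$ for its intrinsic distance. For $z\in W^u(y)$ let
\[
\J(y,z)=\prod_{n\ge1}\frac{\Jac (f|_{W^u})(f^{-n}y)}{\Jac (f|_{W^u})(f^{-n}z)} .
\]
Let $\chi>0$ be smaller than all the positive exponents. We use the following classical facts \cite{bp,ls,ly}, none of which requires the exponents to be nonzero.
\begin{itemize}
\item[(S1)] The entropy of $\mu$ is positive. In particular $u<d$.
\item[(S2)] For every $\tau>0$ there is a measurable function $q\ge1$, with $q\circ f^{\pm1}\le e^\tau q$, such that the following holds for a.e.\ $y$ and all $n\ge0$. The map induced by $Df^n$ on $T_y\M/E^u(y)$ has norm at most $q(y)e^{\tau n}$. The ball of center $y$ and radius $1/q(y)$ in $W^u(y)$ lies in a closed embedded disk of $W^u(y)$ whose second fundamental form is bounded by $q(y)$. For $z$ in this ball,
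\[
\qquad\|Df^{-n}|_{T_zW^u(y)}\|\le q(y)e^{-\chi n},\qquad|\log\J(y,z)|\le q(y)\dist^u(y,z).
\]
\item[(S3)] There is a measurable partition $\xi$ such that $f^{-1}\xi$ refines $\xi$ and, for a.e.\ $y$, the atom $\xi(y)$ is a neighborhood of $y$ in $W^u(y)$ with $\sup_{n\ge0}e^{\chi n}\diam f^{-n}(\xi(y))<\infty$. The conditional measure on $\xi(y)$ has a density proportional to $\J(y,\cdot)$ with respect to the volume of $W^u(y)$.
\end{itemize}
Fix a set of positive measure on which the supremum in (S3) is bounded. For large $m$, a typical orbit visits this set at some time $n\in[2m/3,m]$, and $(f^{-m}\xi)(y)\subset f^{-n}(\xi(f^ny))$. Therefore, for a.e.\ $y$,
\begin{equation}\label{eq:diam}
\diam\,(f^{-m}\xi)(y)\le e^{-\chi m/2}\quad\text{for all large }m .
\end{equation}

We also use two properties of all Borel probability measures on $\M$. First, for a.e.\ $x$ we have $\mu(B(x,r))\ge r^{d+1}$ when $r$ is small. The second is a form of the Lebesgue--Besicovitch density theorem.
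\begin{itemize}
\item[(D)] If measurable sets $\Lambda_n$ increase to a set of full measure, then for a.e.\ $x$ there is $n$ such that $\mu(B(x,r)\setminus\Lambda_n)=o(\mu(B(x,r)))$.
\end{itemize}

\section{Poisson law for almost every diffeomorphism}

\begin{theorem}\label{THM}
Let $(f_\omega)$ be as in Section~\ref{sec:ass}. For $\PP$-a.e.\ $\omega$, every ergodic SRB measure $\mu$ of $f_\omega$ satisfies the Poisson law at $\mu$-a.e.\ $x$. In particular, for such $x$, all $t>0$ and all integers $l\ge0$,
\[
\lim_{r\to0}\mu\Big(\Big\{y:\sum_{0\le n\le t/\mu(B(x,r))}\1_{B(x,r)}(f_\omega^ny)=l\Big\}\Big)=e^{-t}\frac{t^l}{l!}.
\]
\end{theorem}

The case $l=0$ says that the rescaled hitting time of $B(x,r)$ is asymptotically exponential. By \cite{hlv}, so is the rescaled return time. The theorem does not assert that SRB measures exist, and it gives no speed of convergence.

\subsection{An abstract Poisson criterion}
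The following criterion has two error terms, like that of \cite{cc,ps}. The first one asks only for compactness, so that ergodicity can take the place of mixing.

\begin{theorem}\label{thm:abstract}
Let $(f,\mu)$ be an invertible ergodic system and let $\xi$ be a measurable partition refined by $f^{-1}\xi$. Let $\HH$ be a bounded subset of a finite dimensional subspace of $L^\infty(\mu)$. For each $r>0$, let $m,p\ge1$ be integers and let $A$ be an $f^{-m}\xi$-measurable set of measure $\eps>0$. Put $s=m+p$ and assume that $s\eps\to0$ as $r\to0$. Set
\[
\R_1=\inf_{\psi\in\HH}\big\|\eps^{-1}\mu(f^{-p}A\,|\,\xi)-\psi\big\|_1,\qquad
\R_2=\eps^{-1}\mu\Big(A\cap\bigcup_{i=1}^sf^iA\Big).
\]
Then, for every continuous $\alpha:[0,T]\to[0,1]$,
\[
\limsup_{r\to0}\Big|\int\prod_{0\le n<T/\eps}\big(1-\alpha(n\eps)\1_A\circ f^n\big)d\mu-e^{-\int_0^T\alpha}\Big|\le T\limsup_{r\to0}(2\R_1+\R_2).
\]
\end{theorem}

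\begin{proof}
We may assume that $\HH$ is closed, and choose $\psi$ realizing $\R_1$. Then $|\int\psi\,d\mu-1|\le\R_1$. Let $Z_n=\prod_{0\le i<n}(1-\alpha(i\eps)\1_A\circ f^i)$, with $Z_n=1$ for $n\le0$. The function $Z_{n-s}$ is $f^{-(n-p)}\xi$-measurable, and the subset of $f^{-n}A$ where it differs from $Z_n$ has measure at most $\eps\R_2$. Hence
\begin{equation}\label{eq:step}
\big|\EE_\mu[Z_{n+1}-Z_n]+\eps\,\alpha(n\eps)\,\EE_\mu[Z_{n-s}\,\psi\circ f^{n-p}]\big|\le\eps(\R_1+\R_2).
\end{equation}
Given $\delta>0$, the ergodic theorem provides $b$ such that $\|\frac1b\sum_{i<b}\psi\circ f^i-\int\psi\,d\mu\|_1\le\delta$ for all $\psi\in\HH$. For $n\le i<n+b$ we have $\|Z_{i-s}-Z_n\|_1\le(s+b)\eps\to0$. Since $\HH$ is bounded in $L^\infty$, summing \eqref{eq:step} over $b$ consecutive indices gives
\[
\big|\EE_\mu Z_{n+b}-(1-b\eps\alpha(n\eps))\EE_\mu Z_n\big|\le b\eps\,(2\R_1+\R_2+\delta+o(1)),
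\]
uniformly in $n$. We iterate this over $n=0,b,2b,\dots$ and let $r\to0$, then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM}}
Take $\omega$ in the set of full measure where Proposition~\ref{pro:memory} holds for all $1\le u<d$ and all $\chi\in\{1,\frac12,\frac13,\dots\}$. Let $\mu$ be an ergodic SRB measure of $f=f_\omega$, let $x$ be typical for $\mu$, and write $B=B(x,r)$.

Put $m=\lceil\log^2r\rceil$ and $A=\{\mu(B\,|\,f^{-m}\xi)=1\}$, so that $A\subset B$ up to a null set. Almost every point of $B\setminus A$ either belongs to the corona
\[
\A(x,r)=\{y:|\dist(x,y)-r|\le r^{2d+4}\}
\]
or lies in an atom of $f^{-m}\xi$ of diameter greater than $r^{2d+4}$. By Proposition~\ref{pro:corona}, \eqref{eq:diam} and (D), we get $\mu(B\setminus A)=o(\mu(B))$. It is therefore enough to prove the convergence of the process of visits to $A$.

Let $\delta>0$. Proposition~\ref{pro:R1} provides a set $\HH$ and integers $p\precsim\log^2r$ for which $\limsup\R_1\le\delta$. Proposition~\ref{pro:R2} shows that $\R_2\to0$ and $s\eps\to0$. We apply Theorem~\ref{thm:abstract} with $\alpha=1-e^{-w}$, where $w\ge0$ is continuous with compact support in $[0,T)$. As $\delta$ is arbitrary, the Laplace functionals converge to those of the Poisson process. \qed

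\section{Shadowing estimates for regular orbits}\label{sec:shadow}

No invariant measure appears in this section or the next one. We fix $1\le u<d$ and $\chi>0$. Constants depend only on these numbers and on the family $(f_\omega)$. Two constants $\eta>0$ and $\beta\in(0,\chi/8]$ will be chosen in Section~\ref{sec:memory}. For an integer $N$, always assumed large, we set
\begin{equation}\label{eq:scales}
\rho=\frac1{\lceil e^{\beta N}\rceil},\qquad L=\rho^{-1/100},\qquad k=\lfloor N^{1/3}\rfloor,\qquad\ell=2^{-k/2}.
\end{equation}
Note that $e^{-\chi N}\le\rho^7$, and that $N$, $1/\ell$ and $1/\sigma_k$ are all $o(L)$.

Let $\GG$ be the bundle of $u$-planes tangent to $\M$. Identifying a plane with its orthogonal projector, we view $\GG$ as a submanifold of $\RR^{d''}=\RR^{d'}\times\RR^{d'\times d'}$. A diffeomorphism $g$ induces a map $\hat g$ of $\GG$. Given $z\in\GG$, write $\hat g^tz=(y_t,V_t)$. The derivative $Dg(y_t)$ is block triangular, with diagonal blocks
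\[
P_t:V_t\to V_{t+1},\qquad R_t:V_t^\perp\to V_{t+1}^\perp,
\]
where orthogonal complements are taken in the tangent spaces of $\M$. For $m\in\{1,2,4\}$ we say that $z$ is \emph{$m$-regular for $g$} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For $0\le t<t'\le N$,
\[
\|(P_{t'-1}\cdots P_t)^{-1}\|\le mLe^{-\chi(t'-t)},\qquad\|R_{t'-1}\cdots R_t\|\le mL .
\]
\item[(R2)] All but at most $\eta N$ of the times $t\in[1,N]$ are \emph{isolated}, which means that $\bdist(y_t,y_{t'})\ge\ell/m$ for every $t'\ne t$ in $[1,N]$.
\end{itemize}
Below, $g$ and $\tilde g$ denote members of the family $(f_\omega)$.

\begin{lemma}\label{lem:robust}
Let $z$ be $m$-regular for $g$, with $m\le2$. If $\|g-\tilde g\|_{C^1}\le\rho^5$ and the $\tilde g$-orbit of $\tilde z$ in $\GG$ stays within $\rho^5$ of the $g$-orbit of $z$ up to time $N$, then $\tilde z$ is $2m$-regular for $\tilde g$.
\end{lemma}

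\begin{proof}
Condition (R2) follows from $\rho^5=o(\ell)$. After identifying the corresponding spaces by isometries close to the identity, the maps $e^\chi P_t^{-1}$ and $R_t$ change by $O(\rho^5)$. Suppose that all products of consecutive terms of a sequence of $N$ matrices have norm at most $mL$, and perturb each term by at most $\delta$. Expanding, we see that the perturbed products have norm at most $mL(1+mL\delta)^N$. For $\delta\precsim\rho^5$ this is less than $2mL$.
\end{proof}

We now define thin boxes in $\GG$. A chart $\kappa:(-3,3)^u\times(-3,3)^{d-u}\to\M$ gives coordinates $(a,b,S)$ on an open subset of $\GG$: the point is $\kappa(a,b)$, and the plane is the image under $D\kappa$ of the graph of the matrix $S$. We measure these coordinates by their largest entry. Fix finitely many smooth charts whose unit cubes $\{|a|,|b|,|S|<1\}$ cover $\GG$. A \emph{cell} is a subset of one of these unit cubes defined by
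\begin{equation}\label{eq:cell}
\begin{gathered}
a\in a_0+[0,\rho^8)^u,\qquad S\in S_0+[0,\rho^6)^{(d-u)\times u},\\
b-S_0a\in b_0+[0,\rho^{10})^{d-u},
\end{gathered}
\end{equation}
where $a_0,S_0,b_0$ have entries in $\rho^{11}\ZZ$. Its \emph{core} is obtained by removing a proportion $\rho$ from both ends of each interval in \eqref{eq:cell}, and its \emph{inner core} by removing a proportion $2\rho$.

Given a cell, let $Q=a_0+(0,\rho^8)^u$ and let $Q^+$ be the concentric cube three times as wide. A $C^1$ map $h:Q^+\to\RR^{d-u}$ is \emph{admissible} if $|h|\le\rho^{10}$ and $|Dh|\le\rho^6$. It defines a disk
\[
\iota_h(a)=\kappa(a,b_0+S_0a+h(a)).
\]
We write $\hat\iota_h(a)\in\GG$ for this point together with the tangent plane of the disk.

Finally, $\pi$ denotes one of the finitely many coordinate projections $\RR^{d'}\to\RR^u$. By compactness there are a constant $c_0$ and a smooth partition of unity $(\upsilon_\pi)$ on $\GG$ such that $\|(\pi|_V)^{-1}\|\le c_0$ on the support of $\upsilon_\pi$.

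\begin{lemma}\label{lem:shadow}
Fix a cell, a projection $\pi$, two admissible maps $h,\tilde h$, and two maps $g,\tilde g$ with $\|g-\tilde g\|_{C^1}\precsim\rho^9$. Write $(y_t,V_t)=\hat g^t\hat\iota_h(a)$, and let $\E$ be the set of $a\in Q$ such that $\hat\iota_h(a)$ is $4$-regular for $g$ and $\|(\pi|_{V_N})^{-1}\|\le2c_0$.

For each $a\in\E$ there is a unique point $H(a)\in Q^+$ such that the $\tilde g$-orbit $(\tilde y_t,\tilde V_t)$ of $\hat\iota_{\tilde h}(H(a))$ satisfies
\begin{equation}\label{eq:unique}
\max_{0\le t\le N}\dist(y_t,\tilde y_t)\le\rho^{8.5},\qquad\pi\tilde y_N=\pi y_N .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $\dist(y_t,\tilde y_t)\le L^4\rho^9$ and $|V_t-\tilde V_t|\le L^3\rho^6$ for $0\le t\le N$, and $|V_N-\tilde V_N|\le L^7\rho^9$;
\item[(ii)] $H$ is injective, and it is locally the restriction of a $C^1$ diffeomorphism whose Jacobian on $\E$ is $1+O(\rho^5)$.
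\end{itemize}
\end{lemma}

\begin{proof}
The disk $\iota_h$ is the zero set of $F_h(\kappa(a,b))=b-b_0-S_0a-h(a)$. We look for $\tilde y_t=\exp_{y_t}w_t$, and use the maximum norm on sequences $w=(w_t)_{0\le t\le N}$. The solutions of \eqref{eq:unique} correspond to the zeros, in the ball $\|w\|\le\rho^{8.5}$, of
\[
\Psi(w)=\Big(F_{\tilde h}(\tilde y_0),\ \big(w_t-\exp_{y_t}^{-1}\tilde g(\tilde y_{t-1})\big)_{1\le t\le N},\ \pi(\tilde y_N-y_N)\Big).
\]
We have $\|\Psi(0)\|\precsim\rho^9$. On this ball $\|D\Psi-\LL\|\precsim\rho^6$, where
\[
\LL w=\Big(DF_h(y_0)w_0,\ \big(w_t-Dg(y_{t-1})w_{t-1}\big)_{1\le t\le N},\ \pi w_N\Big).
\]

Suppose that $\|\LL w\|\le1$, and split $w_t=w_t^\parallel+w_t^\perp$ along $V_t\oplus V_t^\perp$. The kernel of $DF_h(y_0)$ is $V_0$, so $|w_0^\perp|\precsim1$. From $w_{t+1}^\perp=R_tw_t^\perp+O(1)$ and (R1) we get $|w_t^\perp|\precsim NL$. The last component of $\LL w$ then gives $|w_N^\parallel|\precsim NL$. Solving $w_{t+1}^\parallel=P_tw_t^\parallel+O(NL)$ backwards, we get $|w_t^\parallel|\precsim NL^2$. The source and the target of $\LL$ have the same dimension, so $\LL$ is invertible and
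\begin{equation}\label{eq:green}
\|\LL^{-1}\|\le L^3 .
\end{equation}
Thus $w\mapsto w-\LL^{-1}\Psi(w)$ is a contraction of the ball into itself. Its unique fixed point satisfies
\begin{equation}\label{eq:linear}
\|w\|\le L^4\rho^9,\qquad\|w+\LL^{-1}\Psi(0)\|\precsim L^3\rho^6\|w\|\le\rho^{14}.
\end{equation}

In the exponential chart at $y_t$, write $\tilde V_t$ as the graph of $\Sigma_t:V_t\to V_t^\perp$. We have $\|\Sigma_0\|\precsim\rho^6$. In these charts the derivative of $\tilde g$ at $\tilde y_t$ is $Dg(y_t)+O(L^4\rho^9)$. Hence, as long as $\|\Sigma_t\|\le\rho^5$,
\[
\Sigma_{t+1}=R_t\Sigma_tP_t^{-1}+O(L^4\rho^9+\|\Sigma_t\|^2)=R_t\Sigma_tP_t^{-1}+O(L^4\rho^9).
\]
By (R1) and induction, $\|\Sigma_t\|\precsim L^2e^{-\chi t}\rho^6+L^6\rho^9$ for all $t\le N$. This proves (i).

If $H(a)=H(a')$, then by (i) the $g$-orbits of $\iota_h(a)$ and $\iota_h(a')$ satisfy \eqref{eq:unique}. Uniqueness in the case $\tilde g=g$, $\tilde h=h$ gives $a=a'$. Next, the Jacobian of $\pi g^N\iota_h$ at $a$ equals
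\[
\Jac\iota_h(a)\cdot|\det\pi|_{V_N}|\cdot\prod_{t<N}|\det P_t| .
\]
Each factor is bounded away from zero. By (i), it changes by $O(L^3\rho^6)$ when we pass to $\pi\tilde g^N\iota_{\tilde h}$ at $H(a)$. Hence $(\pi\tilde g^N\iota_{\tilde h})^{-1}\circ\pi g^N\iota_h$ is a local diffeomorphism sending $a$ to $H(a)$, with Jacobian $1+O(\rho^5)$ at $a$. By continuity and uniqueness it agrees with $H$ on a neighborhood of $a$ in $\E$.
\end{proof}

\section{Loss of memory for almost every parameter}\label{sec:memory}

We equip $\RR^{d''}$ with the distance
\[
d_N\big((y,V),(y',V')\big)=\rho^{-13.5}|y-y'|+\rho^{-8.5}|V-V'| .
\]
A \emph{test function} is a function $\phi:\GG\to[0,1]$ which is $1$-Lipschitz for $d_N$. Test functions see details much finer than the thickness $\rho^{10}$ of a cell. The next proposition says that, along regular orbits, they nevertheless cannot tell which disk of the cell we started from.

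\begin{proposition}\label{pro:memory}
One can choose $\eta$ and $\beta$ so that the following holds for $\PP$-a.e.\ $\omega$ and all $N\ge N_0(\omega)$. For every cell, every admissible $h$ and every test function $\phi$,
\[
\frac1{|Q|}\int_{Q_h}\phi(\hat f_\omega^N\hat\iota_h(a))\,da\le\frac1{|Q|}\int_Q\phi(\hat f_\omega^N\hat\iota_0(a))\,da+\rho^{1/4},
\]
where $Q_h$ is the set of $a\in Q$ such that $\hat\iota_h(a)$ is $2$-regular for $f_\omega$.
\end{proposition}

We first show that few regular orbits stay close to a given set of $N$ points. We use Yomdin's bound on local volume growth \cite{yom,gro}, whose constants depend only on bounds for finitely many derivatives. It reads as follows. Let $g$ range over a $C^\infty$-bounded set of maps of $\M$, and $\iota$ over a $C^\infty$-bounded set of maps $[0,1]^u\to\M$. For every $\delta>0$ there are $r_0>0$ and $C$ such that, for all $g,\iota,y$ and $N$,
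\begin{equation}\label{eq:yomdin}
\int_{\iota^{-1}(B_N(y,r_0))}\Jac(g^N\circ\iota)\le Ce^{\delta N}.
\end{equation}
Here $B_N(y,r_0)$ is the set of points whose $g$-orbit stays within $r_0$ of that of $y$ at times $0,\dots,N$.

\begin{lemma}\label{lem:entropy}
There is $\eta>0$, independent of $\beta$, with the following property. Consider a cell, a map $g$ of the family, and a set $Y\subset\M$ of at most $N$ points. Then the set of $a\in Q$ such that $\hat\iota_0(a)$ is $4$-regular for $g$ and
\[
\#\{1\le t\le N:\bdist(g^t\iota_0(a),Y)>\ell\}\le2\eta N
\]
has Lebesgue measure at most $e^{-\chi N/2}$.
\end{lemma}

\begin{proof}
Let $r_0$ be given by \eqref{eq:yomdin} for $\delta=\chi/10$ and for the disks $\iota_0|_Q$, reparametrized by the unit cube. Fix a cover of $\M$ by $C_1$ sets of diameter at most $r_0$. Fix also a finite set $K'\subset K$ such that the action of each element of $K$ is uniformly $r_0/4$-close to that of an element of $K'$.

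Cut $\{0,\dots,N\}$ into $O(N^{3/4})$ blocks of length at most $N^{1/4}$. To a point $a$ of our set, with orbit $y_t$, we attach a record. In each block we note the first time $t$, if there is one, at which $\dist(y_t,\gamma y')\le\ell$ for some $y'\in Y$ and $\gamma\in K$. We also note $y'$ and an element $\gamma'\in K'$ close to $\gamma$. For each earlier time of the block, or for all its times if there is no such $t$, we note a set of the cover containing the orbit point. There are at most $2\eta N+1$ times of this last kind, so there are at most $e^{o(N)}C_1^{2\eta N}$ records.

Since $g$ commutes with $K$ and $\Lip(g)^{N^{1/4}}\ell\to0$, the point $y_{t+i}$ stays within $r_0/2$ of $\gamma'g^iy'$ until the end of the block. Hence the points $\iota_0(a)$ with a given record lie in one set $B_N(y,r_0)$. At regular points, (R1) gives $\Jac(g^N\circ\iota_0)\ge e^{0.9\chi N}$. By \eqref{eq:yomdin}, each record accounts for a measure $O(e^{-0.8\chi N})$. It remains to choose $\eta$ with $C_1^{2\eta}\le e^{\chi/10}$.
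\end{proof}

We now linearize with respect to the remote digits of the parameter. Let $k$ be as in \eqref{eq:scales}. Divide $[-1,1]$ into intervals of length $2\rho^9$, and let $\omega^0$ be obtained from $\omega$ by moving each coordinate of level $k$ to the midpoint of its interval. Then $\omega=\omega^0+\theta$, where $\theta$ is uniform on $[-\rho^9,\rho^9]^{I_k}$ and independent of $\omega^0$. Put $g=f_{\omega^0}$, and let $\tilde X_i$ be the fields of \eqref{eq:taylor} at $\omega^0$.

Fix a cell and a projection $\pi$. Let $\E$ and $(y_t,V_t)$ be as in Lemma~\ref{lem:shadow}, for this $g$ and the disk $\iota_0$. For $a\in\E$, let $\Gamma_t$ be the map $Dg^{N-t}(y_t)$ followed by the projection of $T_{y_N}\M$ onto $T_{y_N}\M\cap\ker\pi$ along $V_N$. Set
\[
A(a)=\Gamma_0\circ\partial_b\kappa,\qquad B_i(a)=\sigma_k\sum_{t=1}^N\Gamma_t\tilde X_i(y_t),
\]
where $\partial_b\kappa$ is evaluated at $\kappa^{-1}(y_0)$. For $v\in\RR^{d-u}$ let
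\[
Z(a,v)=\Big(y_N+A(a)v+\sum_i\theta_iB_i(a),\ V_N\Big)\in\RR^{d''}.
\]
Note that $\E$, $y_N$, $V_N$, $A$ and the $B_i$ do not depend on $\theta$.

Choose a Schwartz function $\psi$ on $\RR^{d-u}$ such that $\hat\psi(\zeta)=\int e^{\mathrm i\zeta\cdot v}\psi(v)\,dv$ takes values in $[0,1]$ and equals $1$ on the unit ball. For $\zeta=(\zeta_1,\zeta_2)\in\RR^{d'}\times\RR^{d'\times d'}$ define
\[
I(\zeta,v)=\frac1{|Q|}\int_\E\big(1-\hat\psi(\rho^{9.5}A(a)^*\zeta_1)\big)\,e^{\mathrm i\zeta\cdot Z(a,v)}\,da .
\]

\begin{lemma}\label{lem:fourier}
For all $\zeta$ and $v$ we have $\EE\big[|I(\zeta,v)|^2\,\big|\,\omega^0\big]\le2\rho^{-8u}e^{-\chi N/2}$.
\end{lemma}

\begin{proof}
Write $|I|^2$ as an integral over pairs $(a,a')\in\E^2$. Only those $a$ with $|A(a)^*\zeta_1|\ge\rho^{-9.5}$ contribute. For such a pair, the conditional expectation of the integrand has modulus at most
\begin{equation}\label{eq:sinc}
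\prod_{i\in I_k}\min\Big(1,\frac1{\rho^9\,|\zeta_1\cdot(B_i(a)-B_i(a'))|}\Big).
\end{equation}
Along the orbit of $a$, the covector $\Gamma_t^*\zeta_1$ vanishes on $V_t$, and its pullback by $Dg^t$ is $\Gamma_0^*\zeta_1$. The second inequality in (R1) therefore gives
\[
|\Gamma_t^*\zeta_1|\succsim L^{-1}\rho^{-9.5}\qquad(1\le t\le N).
\]

Fix $a'$ and apply Lemma~\ref{lem:entropy} with $Y=\{g^t\iota_0(a'):1\le t\le N\}$. Outside a proportion $\rho^{-8u}e^{-\chi N/2}$ of $Q$, a point $a\in\E$ has at least $\eta N$ isolated times $t$ with $\bdist(y_t,Y)>\ell$. For each of these times, (P3) gives an index $i$ such that $|\zeta_1\cdot\Gamma_t\tilde X_i(y_t)|\succsim L^{-1}\rho^{-9.5}$. The support of $\tilde X_i$ has $\bdist$-diameter $O(2^{-k})<\ell/4$. So it contains no point of $Y$ and no $y_{t'}$ with $t'\ne t$, $1\le t'\le N$. Hence these indices are distinct, and for each of them
\[
\rho^9|\zeta_1\cdot(B_i(a)-B_i(a'))|=\rho^9\sigma_k|\zeta_1\cdot\Gamma_t\tilde X_i(y_t)|\ge\rho^{-1/4}.
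\]
Thus \eqref{eq:sinc} is at most $\rho^{\eta N/4}\le e^{-\chi N/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:memory}]
\emph{Choice of the parameters.} Let $\psi_0$ be a smooth probability density with compact support in $\RR^{d''}$. Let $\mathcal V$ be the set of $v\in\rho^{14}\ZZ^{d-u}$ with $|v|\le\rho^{10}$. Put
\[
U_N=\sum_{\text{cells}}\ \sum_\pi\ \sum_{v\in\mathcal V}\int_{\RR^{d''}}|\hat\psi_0(\rho^{14}\zeta)|\,|I(\zeta,v)|\,d\zeta .
\]
The number of terms is bounded by a power of $1/\rho$. By Lemma~\ref{lem:fourier}, $\EE\,U_N\precsim\rho^{-e_0}e^{-\chi N/4}$, where $e_0>0$ depends only on the dimensions. We take $\beta=\chi/(8e_0+8)$. Then $\PP(U_N>\rho)\precsim e^{-\chi N/8}$, so almost surely $U_N\le\rho$ for all large $N$. From now on we assume that $U_N\le\rho$.

\emph{The linearized model does not see $v$.} Fix a cell, a test function $\phi$ and a projection $\pi$. The function $\phi_\pi=\upsilon_\pi\phi$ is $2$-Lipschitz for $d_N$. Extend it to $\RR^{d''}$ by the formula $\sup_{z\in\GG}(\phi_\pi(z)-2d_N(\cdot,z))_+$, and let $\phi^*$ be the convolution of the extension with $\psi_0$ rescaled to width $\rho^{14}$. Then
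\[
0\le\phi^*\le1,\qquad|\phi^*-\phi_\pi|\precsim\rho^{1/2},\qquad|\widehat{\phi^*}(\zeta)|\precsim|\hat\psi_0(\rho^{14}\zeta)| .
\]
Define
\[
\Phi(v)=\frac1{|Q|}\int_\E\phi^*(Z(a,v))\,da,\qquad\Phi_1(v)=\int\Phi(v+\rho^{9.5}v')\psi(v')\,dv' .
\]
Since $0\le\Phi\le1$, the function $\Phi_1$ is Lipschitz with constant $O(\rho^{-9.5})$. By Fourier inversion,
\[
\Phi(v)-\Phi_1(v)=(2\pi)^{-d''}\int\widehat{\phi^*}(-\zeta)\,I(\zeta,v)\,d\zeta,
\]
which is $O(U_N)$ for $v\in\mathcal V$. Consequently
\begin{equation}\label{eq:Phi}
|\Phi(v)-\Phi(0)|\precsim\rho^{1/2}\qquad(v\in\mathcal V).
\end{equation}

\emph{Return to the true map.} Let $h$ be admissible. It varies by $O(\rho^{14})$ on $Q^+$, so $h=v+O(\rho^{14})$ for some $v\in\mathcal V$. We take $v=0$ if $h=0$. Let $H_h:\E\to Q^+$ be the map given by Lemma~\ref{lem:shadow}, from the pair $(g,0)$ to the pair $(f_\omega,h)$. In the notation of its proof, \eqref{eq:taylor} gives
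\[
-\Psi(0)=\big(v,(x_t)_t,0\big)+O(\rho^{14}),\qquad x_t=\sigma_k\sum_i\theta_i\tilde X_i(y_t).
\]
If $\LL w=(v,(x_t)_t,0)$, then $w_0\in\partial_b\kappa\,v+V_0$ and $w_N=Dg^Nw_0+\sum_tDg^{N-t}x_t$ lies in $\ker\pi$. Projecting along $V_N$, we find $w_N=Av+\sum_i\theta_iB_i$. By \eqref{eq:green}, \eqref{eq:linear} and Lemma~\ref{lem:shadow}(i),
\[
d_N\big(\hat f_\omega^N\hat\iota_h(H_h(a)),\,Z(a,v)\big)\precsim\rho^{-13.5}L^3\rho^{14}+\rho^{-8.5}L^7\rho^9\precsim\rho^{1/3}.
\]
Changing variables with Lemma~\ref{lem:shadow}(ii), we obtain
\begin{equation}\label{eq:model}
\frac1{|Q|}\int_{H_h(\E)}\phi_\pi(\hat f_\omega^N\hat\iota_h(a))\,da=\Phi(v)+O(\rho^{1/3}).
\end{equation}

Now let $\tilde a\in Q_h$ be such that $\phi_\pi(\hat f_\omega^N\hat\iota_h(\tilde a))\ne0$. Lemma~\ref{lem:shadow}, applied from $(f_\omega,h)$ to $(g,0)$, associates to it a point $a$ with $|a-\tilde a|\precsim\rho^{8.5}$. If $a\in Q$, then $a\in\E$ by Lemma~\ref{lem:shadow}(i) and Lemma~\ref{lem:robust}, and $H_h(a)=\tilde a$ by uniqueness. So all such $\tilde a$ belong to $H_h(\E)$, except those in a layer along $\partial Q$ of measure $O(\rho^{1/2}|Q|)$. Likewise $H_0(\E)\setminus Q$ has measure $O(\rho^{1/2}|Q|)$. Using \eqref{eq:model} for $h$, then \eqref{eq:Phi}, then \eqref{eq:model} for $0$, we get
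\[
\frac1{|Q|}\int_{Q_h}\phi_\pi\circ\hat f_\omega^N\circ\hat\iota_h\le\frac1{|Q|}\int_Q\phi_\pi\circ\hat f_\omega^N\circ\hat\iota_0+O(\rho^{1/3}).
\]
We conclude by summing over $\pi$.
\end{proof}

\begin{remark}
The parameter is needed only because of the zero exponents. If $\mu$ has none, then for small $\chi$ one may insert a factor $e^{-\chi(t'-t)}$ in the second inequality of (R1). Then $|A(a)v|\le\rho^{14}$ for $v\in\mathcal V$, and \eqref{eq:Phi} holds directly with $g=f_0$ and $\theta=0$.
\end{remark}

\section{Decorrelation from the past: $\R_1$}\label{sec:R1}

In this section $\mu$ is an ergodic SRB measure of $f=f_\omega$, the numbers $u,\chi$ and the partition $\xi$ are as in Section~\ref{sec:ass}, and $\omega$ satisfies the conclusion of Proposition~\ref{pro:memory} for $u$ and $\chi$. Put
\[
N_j=\lfloor(6/5)^j\rfloor,\qquad n_j=N_0+\dots+N_{j-1}.
\]
Let $\rho_j,L_j,\ell_j$ be given by \eqref{eq:scales} with $N=N_j$. Then $\rho_{j+1}\approx\rho_j^{6/5}$ and $n_j\approx n_{j+1}\approx N_j$. We only consider $j\ge j_0$, with $j_0$ large. We take $\tau$ in (S2) so small that $e^{\tau n_{j+1}}\le L_j^{1/4}$ for these $j$. We write $\hat y=(y,E^u(y))$.

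\begin{lemma}\label{lem:cells}
For each $j$ there is a family $\C_j$ of disjoint cells of scale $N_j$ such that, outside a set of $y$ of measure $O(\rho_j)$, the point $\hat y$ lies in the inner core of one of them.
\end{lemma}

\begin{proof}
Cut $\RR^{d''}$ by a randomly translated cubic grid. Its mesh is fixed, and so small that each resulting piece of $\GG$ lies in the unit cube of some chart. In this chart, cut the ranges of $a$, of $S$ and then of $b-S_0a$ by grids with the meshes of \eqref{eq:cell}. Translate each of these three grids along the diagonal by its mesh times an independent random number, uniform in $\{0,\rho_j,\dots,1-\rho_j\}$. Keep the cells which are contained in the piece. A given point of $\GG$ misses the inner cores of the kept cells with probability $O(\rho_j)$. The lemma follows from Fubini's theorem.
\end{proof}

The \emph{label} of a point of $\GG$ at step $j$ is the cell of $\C_j$ which contains it, or the symbol $*$ if there is none. Let $\cc_j(y)$ be the label of $\hat f^{n_j}\hat y$ at step $j$. Let $\bc(y)=(\cc_j(y))_{j\ge j_0}$, and let $\nu$ be the law of $\bc$ under $\mu$.

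\begin{theorem}\label{thm:ac}
For a.e.\ atom of $\xi$, with conditional measure $\lambda$, the law of $\bc$ under $\lambda$ is absolutely continuous with respect to $\nu$.
\end{theorem}

\begin{proof}
We compare $\bc$ with a Markov chain which does not depend on the atom. For $\cc\in\C_j$, let $p_j(\cc,\cdot)$ be the law of the label of $\hat f^{N_j}\hat\iota_0(a)$ at step $j+1$, where $a$ is uniform in the cube $Q$ of $\cc$. Put $p_j(*,*)=1$.

\emph{Good points.} Let $G_i$ be the set of points $y$, satisfying (S2) and (S3) along their orbit, such that $\xi(y)$ contains the ball of center $y$ and radius $1/i$ in $W^u(y)$ and, for every $j\ge i$:
\begin{itemize}
\item[(a)] $\hat f^{n_j}\hat y$ lies in the inner core of a cell of $\C_j$;
\item[(b)] $q(f^ty)\le L_j^{1/2}$ for $0\le t\le n_{j+1}$;
\item[(c)] $\hat f^{n_j}\hat y$ is $1$-regular for $f$ at scale $N_j$.
\end{itemize}
The sets $G_i$ increase to a set of full measure. Indeed, (a) holds eventually by Lemma~\ref{lem:cells} and the Borel--Cantelli lemma, while (b) and (R1) follow from (S2). For (R2), Lemma~\ref{lem:rec} below gives $c,e_1>0$ such that the set
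\[
\{y:\bdist(f^ty,y)\ge c|t|^{-e_1}\text{ for all }t\ne0\}
\]
has measure greater than $1-\eta/2$. By the ergodic theorem, for large $j$ a typical orbit lies in this set at all but $\eta N_j$ of the times in $(n_j,n_{j+1}]$. The times of these visits are isolated, because $\ell_j=o(N_j^{-e_1})$.

\emph{Nested disks.} Fix a large $i$ and a typical atom $\xi_0$ with conditional measure $\lambda$. Let $y\in G_i\cap\xi_0$ and $j\ge i$, and use the coordinates of the cell $\cc_j(y)$. By (S2) and (b), the local unstable manifold of $f^{n_j}y$ contains a graph $\iota_h(Q^+)$ through $f^{n_j}y$, along which $Dh$ varies by $O(L_j\rho_j^8)=o(\rho_j^7)$. Hence $h$ varies by $O(\rho_j^{14})=o(\rho_j^{11})$. By (a), it follows that $h$ is admissible, that $\hat\iota_h(Q)\subset\cc_j(y)$, and that $\hat\iota_h(a)$ lies in the core for all but a proportion $O(\rho_j)$ of the points $a\in Q$. Set
\[
\Delta_j(y)=f^{-n_j}(\iota_h(Q)).
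\]
This disk has intrinsic diameter less than $1/i$, so it is contained in $\xi_0$. By (S2) and (S3), in the coordinate $a$ the density of $\lambda|_{\Delta_j(y)}$ is constant up to a factor $1+O(\rho_j)$.

Two disks of the same level $j$ are equal or disjoint. Indeed, they are open subsets of the same unstable manifold. If they meet, they have a common tangent plane and hence the same cell. The set where the two functions $h$ agree is then open, closed and nonempty in $Q$.

For $z\in\Delta_{j+1}(y)$ and $n_j\le t\le n_{j+1}$, (S2) gives
\[
\dist^u(f^tz,f^ty)\precsim L_j\rho_{j+1}^8=o(\rho_j^9).
\]
With (a), this shows that $\Delta_{j+1}(y)\subset\Delta_j(y)$. It also shows that the tangent planes at $f^tz$ and $f^ty$ differ by $O(L_j\rho_j^9)$. By (c) and Lemma~\ref{lem:robust}, the point $f^{n_j}z$ with its tangent plane is $2$-regular at scale $N_j$.

Let $W_j$ be the union of the disks $\Delta_j(y)$, $y\in G_i\cap\xi_0$. These sets decrease and contain $G_i\cap\xi_0$. Each is a countable disjoint union of disks, on which $\cc_i,\dots,\cc_j$ are $\lambda$-a.e.\ constant.

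\emph{One step.} Let $\Delta$ be a disk of $W_j$, with cell $\cc$, and let $F:\C_{j+1}\cup\{*\}\to[0,1]$. We claim that
\begin{equation}\label{eq:onestep}
\int_{\Delta\cap W_{j+1}}F(\cc_{j+1})\,d\lambda\le\lambda(\Delta)\Big(\sum_{\cc'}p_j(\cc,\cc')F(\cc')+2\rho_j^{1/4}\Big).
\end{equation}
We have $\rho_j^{13.5}=o(\rho_{j+1}^{11})$ and $\rho_j^{8.5}=o(\rho_{j+1}^7)$. So the core of a cell of $\C_{j+1}$ is at $d_{N_j}$-distance at least $1$ from the complement of this cell in $\GG$. Therefore the test function
\[
\phi(z)=\max_{\cc'\in\C_{j+1}}F(\cc')\big(1-d_{N_j}(z,\text{core of }\cc')\big)_+
\]
is at most $F$ of the label of $z$, with equality on the cores. Replacing $F(\cc_{j+1}(y))$ by $\phi(\hat f^{n_{j+1}}\hat y)$ changes the left side of \eqref{eq:onestep} by $O(\rho_j)\lambda(\Delta)$. So does replacing $\lambda|_\Delta$ by the measure of the same mass which is uniform in $a$. In this coordinate $\Delta\cap W_{j+1}$ is contained in $Q_h$. Hence \eqref{eq:onestep} follows from Proposition~\ref{pro:memory}.

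\emph{Conclusion.} Let $F_J(\cc_i,\dots,\cc_J)$ take values in $[0,1]$, and define backwards
\[
F_j(\cc_i,\dots,\cc_j)=\sum_{\cc'}p_j(\cc_j,\cc')F_{j+1}(\cc_i,\dots,\cc_j,\cc').
\]
Summing \eqref{eq:onestep} over the disks of $W_j$ gives $\int_{W_{j+1}}F_{j+1}\,d\lambda\le\int_{W_j}F_j\,d\lambda+2\rho_j^{1/4}$.

Let $\Pi_i$ be the law of the sequence of labels whose terms of index at most $i$ are independent and uniform, and which continues as a Markov chain with kernels $p_j$. With $\delta_i=2\sum_{j\ge i}\rho_j^{1/4}$, we obtain
\[
\int_{G_i}F_J\,d\lambda\le\max F_i+\delta_i\le(\#\C_i+1)\int F_J\,d\Pi_i+\delta_i .
\]
By approximation in $L^1$, the inequality between the extreme terms extends to all Borel functions of $(\cc_j)_{j\ge i}$ with values in $[0,1]$.

Put $\Pi=\sum_i2^{-i}\Pi_i$ and let $\mathcal S$ be a $\Pi$-null set. The sequences which agree from index $i$ on with an element of $\mathcal S$ form a $\Pi_i$-null set. Hence $\lambda(\bc\in\mathcal S)\le\lambda(\M\setminus G_i)+\delta_i$, which tends to zero. Thus $\bc_*\lambda\ll\Pi$ for a.e.\ atom. Since $\nu$ is the average of the measures $\bc_*\lambda$, we have $\nu\ll\Pi$, and almost every $\bc_*\lambda$ gives zero mass to the set $\{d\nu/d\Pi=0\}$. It follows that $\bc_*\lambda\ll\nu$.
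\end{proof}

\begin{proposition}\label{pro:R1}
For $\mu$-a.e.\ $x$ and every $\delta>0$, there are a bounded subset $\HH$ of a finite dimensional subspace of $L^\infty(\mu)$ and positive integers $p=p(r)\precsim\log^2r$ such that
\[
\limsup_{r\to0}\ \inf_{\psi\in\HH}\Big\|\frac{\mu(f^{-p}B(x,r)\,|\,\xi)}{\mu(B(x,r))}-\psi\Big\|_1\le\delta .
\]
\end{proposition}

\begin{proof}
It is enough to treat a fixed $\delta$. Let $\varrho(y,\cdot)$ be a jointly measurable version of the density, with respect to $\nu$, of the law of $\bc$ given $\xi(y)$. Choose a finite sum $\varrho'(y,\bc)=\sum_la_l(y)b_l(\bc)$ of products of bounded functions, with $\|\varrho-\varrho'\|_{L^1(\mu\otimes\nu)}<\delta$. Set
\[
\varphi(z)=\int|\varrho-\varrho'|(y,\bc(z))\,d\mu(y),\qquad\HH=\Big\{\sum_lt_la_l:|t_l|\le\|b_l\|_\infty\Big\}.
\]
Then $\int\varphi\,d\mu<\delta$, and $\varphi$ is bounded because $\int\varrho(y,\cdot)\,d\mu(y)=1$. For every set $U$ which is measurable with respect to $\bc$,
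\begin{equation}\label{eq:rank}
\Big\|\mu(U\,|\,\xi)-\sum_la_l\int_Ub_l(\bc)\,d\mu\Big\|_1\le\int_U\varphi\,d\mu .
\end{equation}

Choose $c>0$ such that $\Lip(f)^{cn_j}\le1/\rho_j$ for all $j$. Write $B=B(x,r)$, and let $j$ be the least index with $n_j\ge\log^2r$. Then $\rho_j$ tends to zero faster than any power of $r$. By the ergodic theorem, the averages of $\varphi\circ f^{-p}$ over $n_j\le p\le(1+c)n_j$ converge a.e.\ to $\int\varphi\,d\mu<\delta$ as $j\to\infty$. They are uniformly bounded. Apply (D) to the sets where they are at most $\delta$ from some index on. For a.e.\ $x$, we find that this range contains an integer $p=p(r)$ with
\begin{equation}\label{eq:window}
\int_{f^{-p}B}\varphi\,d\mu=\int_B\varphi\circ f^{-p}\,d\mu\le(\delta+o(1))\mu(B).
\end{equation}

Let $U$ be the set of $y$ such that $\cc_j(y)$ is a cell whose projection to $\M$ is mapped into $B$ by $f^{p-n_j}$. The images of these projections have diameter $O(\rho_j^7)$. Hence
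\[
U\subset f^{-p}B\subset U\cup f^{-p}\A(x,r)\cup\{\cc_j=*\}.
\]
By Proposition~\ref{pro:corona}, Lemma~\ref{lem:cells} and the bound $\mu(B)\ge r^{d+1}$, we have $\mu(f^{-p}B\setminus U)=o(\mu(B))$. The result follows from \eqref{eq:rank} and \eqref{eq:window}.
\end{proof}

\section{Absence of short returns: $\R_2$}

Here $\mu$ is an ergodic SRB measure of any map $f$ of the family. The next lemma says that positive entropy forces a positive recurrence rate. This is known (see \cite{sau}), and we recall the argument.

\begin{lemma}\label{lem:rec}
There is $e_1>0$ such that $\inf_{t\ne0}|t|^{e_1}\,\bdist(f^ty,y)>0$ for $\mu$-a.e.\ $y$.
\end{lemma}

\begin{proof}
The map $f$ acts by group translations between the orbits of $K$. So the quotient system on $\M/K$ has the same entropy as $\mu$ \cite{lw}, and this entropy is positive. We work in the quotient.

For a given center and Lebesgue almost every radius, the $s$-neighborhood of the sphere has measure $O(s)$. Finitely many small balls of this kind generate a partition $\mathcal P$ whose entropy rate $h$ is positive. By the Borel--Cantelli lemma, for a.e.\ $y$ the distance from $f^ty$ to their spheres is at least $c(y)(1+t)^{-2}$ for all $t\ge0$. As $f$ is Lipschitz, there is $C$ such that, for large $n$, the ball $B(y,e^{-Cn})$ lies in the atom of $y$ in $\bigvee_{t<n}f^{-t}\mathcal P$. By the theorem of Ornstein and Weiss \cite{ow}, the first return time of $y$ to this atom is $e^{(h+o(1))n}$. Hence $\bdist(f^ty,y)\ge e^{-Cn}$ for $1\le t\le e^{hn/2}$ and large $n$. This proves the claim for $t>0$, and the same argument applies to $f^{-1}$.
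\end{proof}

We conclude with the density argument of \cite[Section 7]{ps}.

\begin{proposition}\label{pro:R2}
Let $n=\lfloor\log^4r\rfloor$. For $\mu$-a.e.\ $x$, the ball $B=B(x,r)$ satisfies
\[
\mu\Big(B\cap\bigcup_{i=1}^nf^iB\Big)=o(\mu(B))\qquad\text{and}\qquad n\mu(B)\le1+o(1).
\]
\end{proposition}

\begin{proof}
Let $\Lambda_l$ be the set where the infimum in Lemma~\ref{lem:rec} is at least $1/l$. If $y\in B\cap f^iB$ with $1\le i\le n$, then $\bdist(f^{-i}y,y)<2r$. For fixed $l$ and small $r$, this excludes $y\in\Lambda_l$. The first claim follows from (D). The second follows from the first, because $B\setminus\bigcup_{i=1}^nf^iB$ has $n$ disjoint iterates.
\end{proof}

\section{Application to conservative systems}\label{sec:cons}

Let $K$ be trivial, and suppose that $f_0$ preserves a smooth volume or a symplectic form. The perturbation can be chosen so as to preserve the same structure. Work in finitely many charts where the structure is standard. Let $\vartheta$ be a bump function equal to $1$ on the unit ball, and let
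\[
F(y)=(y_j-y_j^0)\,\vartheta(2^k(y-y^0)),
\]
where $y^0$ runs over a maximal $2^{-k}$-separated set and $1\le j\le d$. In the volume preserving case use the fields $\partial_jF\,\partial_i-\partial_iF\,\partial_j$ with $i\ne j$. In the symplectic case use the Hamiltonian fields of the functions $F$. These families satisfy (P1)--(P3) for large $k$, and for small $k$ we repeat one of them.

\begin{corollary}
For $\PP$-a.e.\ $\omega$, at Lebesgue almost every point $x$ where $f_\omega$ has a positive Lyapunov exponent, the ergodic component of the volume through $x$ satisfies the Poisson law at $x$.
\end{corollary}

\begin{proof}
By Pesin's entropy formula and Ruelle's inequality, almost every ergodic component of the volume has entropy equal to the sum of its positive exponents. By \cite{ly}, those with a positive exponent are SRB measures. Theorem~\ref{THM} applies to all of them at once.
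\end{proof}

The positive exponent cannot be dispensed with. Near a nondegenerate elliptic fixed point of an area preserving map, KAM circles fill a set of positive area, and they do so for all nearby conservative maps. A circle rotation has at most three return times to an interval, so its return times are not asymptotically exponential.

\section{Compact group extensions}

Suppose now that $\dim K>0$. Each $f_\omega$ is then a $K$-extension of a diffeomorphism $\bar f_\omega$ of $\M/K$. The vector fields which generate the action are preserved by $f_\omega$. Hence, for every $\omega$, all the invariant measures have at least $\dim K$ zero exponents.

\begin{corollary}
For $\PP$-a.e.\ $\omega$, every ergodic measure of $f_\omega$ which projects to an SRB measure of $\bar f_\omega$ satisfies the Poisson law almost everywhere.
\end{corollary}

\begin{proof}
Such a measure has the same entropy and the same positive exponents as its projection. So it satisfies the entropy formula, and it is an SRB measure by \cite{ly}.
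\end{proof}

This class also shows that Theorem~\ref{THM} cannot hold for all maps, by the arithmetic mechanism exploited in \cite{grs}. On the flat torus $\mathbb T^3$, let $f_0$ be the product of a hyperbolic automorphism of $\mathbb T^2$ with the rotation by a Liouville number $\alpha$. Lebesgue measure is an ergodic SRB measure. There are infinitely many fractions $l/n$ with $|\alpha-l/n|\le n^{-8}$. Take $r=n^{-2}$. Up to time $1/\mu(B(x,r))\approx n^6$, the third coordinate of the orbit of $y$ stays within $O(n^{-2})$ of $y_3+n^{-1}\ZZ$. So the ball is visited with probability $O(1/n)$, whereas the Poisson law would give the limit $1-e^{-1}$. Thus the Poisson law fails for $f_0$ at every point.

\appendix

\section{Coronas for SRB measures}

We estimate coronas along unstable manifolds, as in \cite{cc,bs}. No assumption is needed here, because our coronas are very thin.

\begin{proposition}\label{pro:corona}
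Let $\mu$ be an ergodic SRB measure of a smooth diffeomorphism. For $\mu$-a.e.\ $x$ we have $\mu(\A(x,r))=o(\mu(B(x,r)))$ as $r\to0$.
\end{proposition}

\begin{proof}
Write $\A=\A(x,r)$ and $s=r^{2d+4}$, and let $D(y,\delta)$ denote the ball in $W^u(y)$. Let $\Lambda_n$ be the set of $y$ such that $q(y)\le n$ and $D(y,1/n)\subset\xi(y)$. Fix $n$, and take $\delta>0$ and $r$ small in terms of $n$.

Let $y\in\Lambda_n\cap\A$. In normal coordinates at $y$, the disk $D(y,\delta)$ lies in the graph of a function with second derivative $O(n)$, defined on the ball of radius $2\delta$ of $E^u(y)$. Near $x$, the function $\dist(x,\cdot)^2$ has a small gradient and a Hessian close to twice the metric. So its restriction to the graph has second derivative at least $1$ along every line of that ball. On $\A$ it differs from $r^2$ by at most $s$. Hence $\A$ cuts each line in a set of length $O(\sqrt s)$. By Fubini's theorem, (S2) and (S3), the conditional measure $\lambda$ on $\xi(y)$ satisfies
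\[
\lambda(D(y,\delta)\cap\A)\le C_n\sqrt s\;\lambda(D(y,\delta/2)).
\]

In each atom of $\xi$, take a maximal subset of $\Lambda_n\cap\A$ which is $\delta$-separated for $\dist^u$. The corresponding disks $D(y,\delta)$ cover $\Lambda_n\cap\A$ in this atom, and the disks $D(y,\delta/2)$ are disjoint. Summing, and then integrating over the atoms, we get $\mu(\Lambda_n\cap\A)\le C_nr^{d+2}$.

For a.e.\ $x$ this is $o(\mu(B(x,r)))$. By (D), we can choose $n$ so that
\[
\mu(\A\setminus\Lambda_n)=o\big(\mu(B(x,r))+\mu(\A)\big).
\]
Adding the two estimates proves the proposition.
\end{proof}

\end{document}
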